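\documentclass[12pt,centertags,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper,width=16.2cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theo]{Definition}

\newcommand{\cali}[1]{\mathscr{#1}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Bif}{\mathrm{Bif}}
\newcommand{\Tb}{T_{\mathrm{bif}}}
\newcommand{\Hd}{\mathcal H_d(\P^k)}
\newcommand{\Ch}{\mathrm{Ch}}

\title[Flat graphs and higher bifurcation currents]
{Flat graphs, higher bifurcation currents and stratification of the bifurcation locus of endomorphisms of $\P^k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

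\begin{document}

\begin{abstract}
In the space of degree $d$ endomorphisms of $\P^k$, with $k,d\ge2$, we prove that the support of the bifurcation measure is strictly smaller than the bifurcation locus. The supports of the successive powers of the bifurcation current are in fact distinct up to an order which is asymptotic, as $d\to\infty$, to the dimension of the moduli space. This occurs in an open set where the post-critical set behaves like finitely many marked critical orbits, and where stability implies the holomorphic motion of the whole Julia set.
\end{abstract}

\maketitle

\section{Introduction and results}

Let $f:M\times\P^k\to M\times\P^k$, $f(\lambda,x)=(\lambda,f_\lambda(x))$, be a \emph{holomorphic family of endomorphisms of degree $d\ge2$}, parametrized by a connected complex manifold $M$. We write $\mu_\lambda$ for the equilibrium measure of $f_\lambda$, $J_\lambda$ for its support and $L(\lambda)$ for the sum of its Lyapunov exponents. The function $L$ is continuous and plurisubharmonic (see \cite{DS2}), and $\Tb:=dd^cL$ is the \emph{bifurcation current}.

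By the work of Berteloot, Bianchi and Dupont \cite{BBD}, the vanishing of $\Tb$ is a notion of stability which extends that of Ma\~n\'e--Sad--Sullivan \cite{MSS} and Lyubich \cite{Ly}; see also \cite{BBu}, \cite{BJX}. Berteloot and Brevard \cite{BBr} expressed it as a normality property of the post-critical set, namely the convergence of a ramification current.

The powers of $\Tb$, introduced by Bassanelli and Berteloot \cite{BB}, measure how many independent bifurcations occur near a parameter. Setting $\Bif_p:=\supp\Tb^p$, one gets a chain
\begin{equation}\label{chain}
\Bif_1\supset\Bif_2\supset\Bif_3\supset\cdots
\end{equation}
whose first term is the bifurcation locus. In the space $\Hd$ of all endomorphisms of degree $d$, it ends at the dimension
$$D=(k+1)\left(\binom{d+k}{k}-k-1\right)$$
of the moduli space, and $\Bif_D$ is the preimage of the support of the \emph{bifurcation measure}.\\

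When $k=1$ the chain \eqref{chain} is strictly decreasing. Each critical point carries its own bifurcation current, whose square vanishes, and one may keep some critical points in attracting basins while the others bifurcate (see \cite{DM}, \cite{DF}, \cite{Du1}).

When $k\ge2$ the critical set has positive dimension, and a single bifurcation may be expected to produce as many others as the parameter space allows. The bifurcation locus has non-empty interior (\cite{Du2}, \cite{BT}, \cite{Ta}, \cite{Bie}), and so does $\Bif_D$, by Gauthier, Taflin and Vigny \cite{GTV}. This leads to the question whether $\Bif_1=\Bif_D$ in $\Hd$ (see \cite{Du2}, \cite{AB}). The main evidence for this equality is the following result. The regular polynomial skew products $(z,w)\mapsto(\mathsf p(z),\mathsf q(z,w))$ of degree $d$ over a fixed polynomial $\mathsf p$ form a family ${\rm Sk}(\mathsf p)$, which has $D':=(d^2+3d-4)/2$ moduli.

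\begin{theo}[Astorg--Bianchi \cite{AB}]\label{TheoAB}
Assume that the Julia set of $\mathsf p$ is not totally disconnected and that $\mathsf p$ is conjugate neither to a power map nor to a Chebyshev polynomial. Then $\Bif_1=\Bif_{D'}$ in ${\rm Sk}(\mathsf p)$.
\end{theo}

We answer the question negatively in every dimension and degree. We also show that, in large degree, almost all the one-dimensional stratification survives. Set
$$N_1:=\binom{d+k}{k}-2k,\qquad N_2:=(k+1)\left(\binom{d+k-3}{k}-\binom{3k-1}{k}\right),$$
and $N:=\max(N_1,N_2)$. One has $N\ge2$, and $N/D\to1$ when $k$ is fixed and $d\to\infty$. Our main result is the following.

\begin{theo}\label{MainTheo}
For all $k\ge2$ and $d\ge2$, one has in $\Hd$:
$$\Bif_1\supsetneq\Bif_2\supsetneq\cdots\supsetneq\Bif_N\supsetneq\Bif_{N+1}.$$
In particular, the support of the bifurcation measure is a proper subset of the bifurcation locus.
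\end{theo}

It follows from a more precise statement.

\begin{theo}\label{TheoU}
For all $k\ge2$ and $d\ge2$ there is an open set $\cali U\subset\Hd$, on which $\Tb^N\ne0$, such that every holomorphic family whose members belong to $\cali U$ has the following properties:
\begin{itemize}
\item[i)] $\Bif_{p+1}$ is nowhere dense in $\Bif_p$, for every $p\ge1$;
\item[ii)] if $M$ is simply connected and $\Tb=0$, then the Julia sets $J_\lambda$ move holomorphically, and the motion conjugates the dynamics.
\end{itemize}
\end{theo}

In ii) the motion is defined on the whole Julia set, whereas the theory of \cite{BBD} provides it on a set of full measure. For skew products the picture is complete, and it shows that the first assumption of Theorem \ref{TheoAB} cannot be removed.

\begin{coro}\label{CoroSk}
Let $\mathsf p(z)=(z^d-1)/\epsilon$, with $\epsilon>0$ small enough. Then all the inclusions $\Bif_1\supset\cdots\supset\Bif_{D'}$ are strict in ${\rm Sk}(\mathsf p)$.
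\end{coro}

We do not know whether $\Bif_p\ne\Bif_{p+1}$ in $\Hd$ when $N<p<D$.\\

Our mechanism is opposite to that of the blenders of \cite{Du2} and \cite{Ta}. The Julia sets of our maps project injectively on a complex line, and the relevant pieces of the post-critical set are finitely many graphs which are almost constant for this projection. Each graph meets the Julia set at most once, and plays the part of a marked critical point. Section \ref{Section2} draws the consequences of this structure. Section \ref{Section3} constructs such maps with many independent bifurcations.\\

\noindent{\bf Notations:} The projection $M\times\P^k\to M$ is denoted $\pi$ and the critical divisor of $f$ is denoted $C_f$. The slice at $\lambda$ of a set $V\subset M\times\P^k$ is $V_\lambda$. We use the sup norm on $\C^{k-1}$, and $D(a,r)$ is the open disc of center $a$ and radius $r$ in $\C$. The monic Chebyshev polynomial of degree $e$ is $\Ch_e$; its critical points are simple and its critical values belong to $\{-2,2\}$. We refer to \cite[Chapter III]{Dem} for the products of currents and the Chern--Levine--Nirenberg inequalities.

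\section{The role of flat graphs in the bifurcation theory}\label{Section2}

Let $\widehat T:=\lim_nd^{-n}(f^n)^*\omega$ be the Green current of the family, where $\omega$ is the Fubini--Study form of $\P^k$. It has continuous local potentials, it satisfies $f^*\widehat T=d\,\widehat T$, and the slices of $\widehat T^k$ are the measures $\mu_\lambda$. We shall use the formula of Bassanelli and Berteloot \cite{BB}:
\begin{equation}\label{ddcL}
\Tb=\pi_*\big(\widehat T^k\wedge[C_f]\big).
\end{equation}

Fix affine coordinates $(z,w)\in\C^{k-1}\times\C$ on a chart of $\P^k$, a polydisc $\Delta\subset\C^{k-1}$, a bounded open set $O\subset\C$ and $\eta>0$. Set $\mathbb D:=\Delta\times O$. A \emph{flat graph} is the graph of a holomorphic function $v:\Delta\to\C$ whose image has diameter at most $\eta$. A \emph{family of flat graphs} is a hypersurface $V=\{w=v(\lambda,z)\}$ whose slices are flat graphs, where $v$ is holomorphic in $(\lambda,z)$.

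Suppose that $f_\lambda^{-1}(\overline{\mathbb D})\subset\mathbb D$ for every $\lambda$. The closed set
$$K:=\bigcap_{n\ge0}f^{-n}(M\times\overline{\mathbb D})$$
is then totally invariant. It contains the support of $\widehat T^k$, and $J_\lambda\subset K_\lambda$. Indeed, let $\Omega_0=\omega^k+dd^c\Phi$ be a smooth probability measure supported in $\mathbb D$. As $\Phi$ is bounded by a multiple of $\omega^{k-1}$, the forms $d^{-kn}(f^n)^*\Phi$ tend to $0$. Thus $d^{-kn}(f^n)^*\Omega_0$ tends to $\widehat T^k$, and to $\mu_\lambda$ on each fiber.

\begin{definition}\label{DefThin}
A family $f$ is \emph{thin} if, locally on $M$, one may choose $(z,w)$, $\Delta$, $O$, $\eta$ and $\Delta'\Subset\Delta$ so that:
\begin{enumerate}
\item $f_\lambda^{-1}(\overline{\mathbb D})\subset\mathbb D$ for every $\lambda$;
\item if $V$ is a family of flat graphs and $V_{\lambda_0}$ meets $K_{\lambda_0}$, then, above some neighbourhood of $\lambda_0$, there is an open subset of $V\cap\{z\in\Delta'\}$ which contains $V\cap K$ and which $f$ maps biholomorphically onto a family of flat graphs $V'$;
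\item $C_f\cap K$ is covered by finitely many disjoint open subsets of $C_f$, on which $C_f$ is smooth and reduced, and which $f$ maps biholomorphically onto families of flat graphs $V_1,\dots,V_m$.
\end{enumerate}
\end{definition}

The existence of thin families with many bifurcations is the content of the following lemma, which is proved in the next section.

\begin{lemma}\label{LemmaTech}
There is an open set $\cali U\subset\Hd$ such that:
\begin{itemize}
\item[a)] every holomorphic family whose members belong to $\cali U$ is thin;
\item[b)] $\Tb^N\ne0$ for some holomorphic family whose members belong to $\cali U$.
\end{itemize}
When $k=2$ and $\mathsf p$ is as in Corollary \ref{CoroSk}, one may also choose $\cali U$ so that $\Tb^{N_1}\neq0$ for some family contained in $\cali U\cap{\rm Sk}(\mathsf p)$.
\end{lemma}

Let $f$ be thin and let $V=\{w=v(\lambda,z)\}$ be a family of flat graphs. We set
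$$\cali H_V:=\{\lambda\;\colon\;V_\lambda\cap K_\lambda\ne\emptyset\},\qquad S_V:=\pi_*\big(\widehat T^k\wedge[V]\big).$$
The set $\cali H_V$ is closed, and $S_V$ is a positive closed $(1,1)$-current supported on it. By the Poincar\'e--Lelong formula, $S_V=dd^cG_V$, where $G_V$ is the plurisubharmonic function given almost everywhere by
\begin{equation}\label{GV}
G_V(\lambda)=\int\log|w-v(\lambda,z)|\;d\mu_\lambda(z,w).
\end{equation}
The functions $\log|w-v(z)|$, for $v$ bounded by a given constant, form a bounded set in $L^1_{\rm loc}(\Delta\times\C)$. The Chern--Levine--Nirenberg inequality therefore bounds $|G_V|$, locally on $M$, by a constant which only depends on $\sup|v|$.

Since $f^*\widehat T=d\,\widehat T$ and $\widehat T^k$ is supported on $K$, the conditions (2) and (3), together with \eqref{ddcL}, give
\begin{equation}\label{decomp}
S_V=d^{-k}S_{V'}\qquad\text{and}\qquad\Tb=d^{-k}\sum_{j=1}^mS_{V_j}.
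\end{equation}

The next lemma is the analogue for flat graphs of the vanishing of the square of the current of a marked critical point (see \cite{DF}).

\begin{lemma}\label{LemmaWedge}
Let $\Theta$ be a positive closed current on an open subset of $M$. If $\supp\Theta\subset\cali H_V$, then $S_V\wedge\Theta=0$.
\end{lemma}

\begin{proof}
Take $\lambda\in\cali H_V$ and $x\in V_\lambda\cap K_\lambda$. As $f_\lambda(x)\in V'_\lambda\cap K_\lambda$, the condition (2) can be iterated. For every $n$ it gives a family of flat graphs $V^n$, defined near $\lambda$, which contains $f^n(\lambda,x)$ and satisfies $S_V=d^{-kn}S_{V^n}$.

The family $V^n$ contains the image by $f^n$ of a neighbourhood of $V\cap K$ in $V$. Its germ at each point of $\cali H_V$ is therefore uniquely determined. So $u_n:=d^{-kn}G_{V^n}$ is a well-defined function on $\cali H_V$, and near each point of $\cali H_V$ it is the restriction of a bounded potential of $S_V$. Hence
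$$S_V\wedge\Theta=dd^c(u_n\Theta).$$
Near $\cali H_V$, the graphs of $V^n$ stay within distance $2\eta$ of $O$. It follows that $|u_n|\le Cd^{-kn}$, where $C$ is locally uniform and independent of $n$. We conclude by letting $n$ tend to infinity.
\end{proof}

\begin{lemma}\label{LemmaOne}
In a thin family, a flat graph meets $K_\lambda$ in at most one point. In particular, $w$ is injective on $J_\lambda$.
\end{lemma}

\begin{proof}
Let $x,x'\in K_\lambda$ lie on the same flat graph. By (2), their images by $f_\lambda^n$ lie on a common flat graph for every $n$. Moreover, $z(x)$ and $z(x')$ are the images of $z(f_\lambda^n(x))$ and $z(f^n_\lambda(x'))$ by the same composition of $n$ holomorphic maps from $\Delta$ to $\Delta'$. Such maps contract the Kobayashi distance of $\Delta$ by a uniform factor, and the two points to which they are applied stay in $\Delta'$. Thus $z(x)=z(x')$, and $x=x'$. The last assertion concerns the graphs of constant functions.
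\end{proof}

We also recall a standard fact (see \cite{BB}).
\begin{itemize}
\item[$(\ast)$] If $u$ is continuous and plurisubharmonic and $(dd^cu)^p=0$, then $(dd^c(u\circ\varphi))^p=0$ for every holomorphic map $\varphi$ with values in the domain of $u$.
\end{itemize}
In local coordinates, this holds for almost every small translate of $\varphi$ by slicing, and then for $\varphi$ by uniform convergence.

\begin{proof}[Proof of Theorem \ref{TheoU}]
Let $\cali U$ be given by Lemma \ref{LemmaTech}. By $(\ast)$, we have $\Tb^N\ne0$ on $\cali U$. It remains to prove i) and ii) for a thin family.

i) Let $U$ be a small open set which meets $\Bif_p$, and set $I(\lambda):=\{j\;\colon\;\lambda\in\cali H_{V_j}\}$. Choose $\lambda_0\in U\cap\Bif_p$ for which the cardinality of $I(\lambda_0)$ is minimal. As the sets $\cali H_{V_j}$ are closed, $I(\lambda)\subset I(\lambda_0)$ on a neighbourhood $U_0\subset U$ of $\lambda_0$. By minimality, equality holds on $U_0\cap\Bif_p$.

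If $j\notin I(\lambda_0)$, then $S_{V_j}=0$ on $U_0$. If $j\in I(\lambda_0)$, then $U_0\cap\Bif_p\subset\cali H_{V_j}$, and Lemma \ref{LemmaWedge} gives $S_{V_j}\wedge\Tb^p=0$ on $U_0$. By \eqref{decomp}, $\Tb^{p+1}=0$ on $U_0$. Thus $\lambda_0\in\Bif_p\setminus\Bif_{p+1}$.

ii) By \cite{BBD} and \cite[Section 2]{BBr}, the family admits an equilibrium lamination $\cali L$. This is a relatively compact set of holomorphic maps $\gamma:M\to\P^k$, invariant under $f$, with pairwise disjoint graphs, whose values at each $\lambda$ form a subset of $J_\lambda$ of full $\mu_\lambda$-measure. As $\gamma(\lambda)\in\supp\mu_\lambda$ for every $\lambda$, the evaluation at $\lambda$ maps the compact set $\overline{\cali L}$ onto $J_\lambda$.

Let $\gamma=\lim\gamma_n$ and $\gamma'=\lim\gamma'_n$, with $\gamma_n,\gamma_n'\in\cali L$, and assume that $\gamma(\lambda_0)=\gamma'(\lambda_0)$. By Lemma \ref{LemmaOne}, near $\lambda_0$ each function $w\circ\gamma_n-w\circ\gamma'_n$ either has no zero or vanishes identically. Hurwitz's lemma gives $w\circ\gamma=w\circ\gamma'$ near $\lambda_0$, and then $\gamma=\gamma'$ by Lemma \ref{LemmaOne} again. The evaluations $\overline{\cali L}\to J_\lambda$ are therefore homeomorphisms, and they commute with the dynamics.
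\end{proof}

\begin{proof}[Proof of Theorem \ref{MainTheo} and Corollary \ref{CoroSk}]
For $p\le N$ the set $\Bif_p$ meets $\cali U$, so that $\Bif_{p+1}\ne\Bif_p$ by Theorem \ref{TheoU} i). When $k=2$, the same argument applies in ${\rm Sk}(\mathsf p)$ for $p\le N_1$, by the last assertion of Lemma \ref{LemmaTech} and $(\ast)$. In that case $N_1=D'-1$.
\end{proof}

\section{Proof of Lemma \ref{LemmaTech}}\label{Section3}

We proceed in five steps. The first two reduce the problem to a question about rational functions on complete intersection curves. The third one produces $N_1$ independent bifurcations, and the last two produce $N_2$ of them.\\

{\it Step $1$: From curves to thin families.}\\

Let $P=(P_1,\dots,P_{k-1})$, $R$ and $Q$ be homogeneous forms of degree $d$ without common zero in $\P^k$. Set
$$\Gamma:=\{P=0\},\qquad h:=R/Q,\qquad u:=P/Q,\qquad\Gamma_O:=\Gamma\cap h^{-1}(\overline O).$$

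\begin{definition}
We say that $(P,R,Q)$ is a \emph{model}, for the coordinates $(z,w)$ and the open set $O$, if:
\begin{itemize}
\item[--] $\Gamma_O$ lies in the affine chart and $dP$ has rank $k-1$ along $\Gamma_O$;
\item[--] $w|_\Gamma$ is an injective immersion on $\Gamma_O$, and $w(\Gamma_O)\subset O$;
\item[--] the critical points of $h|_\Gamma$ in $\Gamma_O$ are simple and their values belong to $O$.
\end{itemize}
\end{definition}

To a model and to $\epsilon>0$ we associate the endomorphism of $\P^k$ which is given in the coordinates $(z,w)$ by
$$f_\epsilon:=(u/\epsilon,\,h).$$

\begin{lemma}\label{L1}
For $\epsilon$ small enough, $f_\epsilon$ has a neighbourhood in $\Hd$ such that every family contained in it is thin. The graphs $V_j$ correspond to the critical points of $h|_\Gamma$ in $\Gamma_O$. Those of $f_\epsilon$ converge uniformly, as $\epsilon\to0$, to the corresponding critical values.
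\end{lemma}

\begin{proof}
The map $(u,w)$ is a local biholomorphism along $\Gamma_O$ and is injective on this compact set. We may thus find $s>0$ and an open set $\Omega$, with $w(\Gamma_O)\subset\Omega\Subset O$, such that $(u,w)$ identifies a neighbourhood $W$ of $\Gamma_O$ with $\{\|u\|<s\}\times\Omega$. We may assume that these coordinates extend past $\overline W$, and that the zero set of $\partial h/\partial w$ in $\overline W$ consists of disjoint reduced graphs $w=\varphi_j(u)$, with $\varphi_j$ taking values in $\Omega$. Choose polydiscs $\Delta'\Subset\Delta$ with $z(\overline W)\subset\Delta'$. Choose $\eta>0$ small, with $4\eta<{\rm dist}(w(\Gamma_O),\partial\Omega)$.

The sets $f_\epsilon^{-1}(\overline{\mathbb D})$ shrink to $\Gamma_O$ as $\epsilon\to0$. For $\epsilon$ small and $g$ close to $f_\epsilon$, we thus have
$$g^{-1}(\overline{\mathbb D})\subset W\cap\{{\rm dist}(w,w(\Gamma_O))<\eta\}\subset\mathbb D .$$
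This gives (1). On $W$ we may write $g=(u/\epsilon+e,\,\tilde h)$, where $\|e\|\le1$ and $|\tilde h-h|\le1$.

We claim that, for every holomorphic map $\varphi:\{\|u\|<s\}\to\Omega$, the part of the graph $w=\varphi(u)$ which $g$ sends into $\Delta\times\C$ is mapped biholomorphically onto a flat graph. Indeed, for $z'\in\Delta$, consider the equation
$$u=\epsilon\,\big(z'-e(u,\varphi(u))\big).$$
Its right-hand side takes values in $\{\|u\|\le C\epsilon\}$ and, by the Cauchy estimates, is a contraction of this set. It has a unique solution $u(z')$, which depends holomorphically on $z'$ and on any parameters. The image is the graph of $z'\mapsto\tilde h(u(z'),\varphi(u(z')))$. The function $\tilde h(u,\varphi(u))$ is bounded on $\{\|u\|<s\}$ independently of $\epsilon$ and $\varphi$. Its oscillation on $\{\|u\|\le C\epsilon\}$ is therefore $O(\epsilon)$, and the claim holds for $\epsilon$ small.

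Let now $V=\{w=v(z)\}$ be a flat graph which meets $K$, or which is close to such a graph. Then $v(\Delta)$ lies in a disc of radius $3\eta$ centered on $w(\Gamma_O)$. The derivative of $v$ on $\Delta'$ is $O(\eta)$. Hence, if $\eta$ has been chosen small enough, $w\mapsto v(z(u,w))$ is a contraction of this disc for every $u$. So $V\cap W$ is a graph $w=\varphi(u)$, and the claim gives (2).

Finally, in the coordinates $(u,w)$ the Jacobian of $f_\epsilon$ is $\epsilon^{1-k}\,\partial h/\partial w$. For $g$ close to $f_\epsilon$, the critical divisor of $g$ in $W$ consists of reduced graphs close to those of the $\varphi_j$, and the claim gives (3). For $f_\epsilon$ itself, $V_j$ is the graph of $z'\mapsto h(\epsilon z',\varphi_j(\epsilon z'))$.
\end{proof}

For a compact family of models, $\Delta$, $\eta$ and $\epsilon$ can be chosen uniformly. We let $\cali U$ be the union of all the neighbourhoods given by Lemma \ref{L1}. As thinness is a local property, the assertion a) of Lemma \ref{LemmaTech} holds.\\

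{\it Step $2$: A criterion for the non-vanishing of $\Tb^n$.}\\

Let $A\subset\C$ be finite and let $O:=\bigcup_{a\in A}D(a,\rho_0)$, where the closed discs are disjoint. Let $a_1,\dots,a_n$ be points of $A$, not necessarily distinct, and let $\cali P\subset\C^n$ be the closed polydisc of center $0$ and radius $\rho<\rho_0$.

\begin{lemma}\label{L2}
Assume that, for every small $r>0$, there is a holomorphic family of models for $O$, parametrized by $t$ near $\cali P$, with coordinates $(z,w)$ independent of $t$, such that:
\begin{itemize}
\item[i)] $w(\Gamma_O)\subset\bigcup_{a\in A}D(a,r)$, and $h$ maps $\Gamma_O\cap w^{-1}(D(a,r))$ onto $\overline O$ for every $a\in A$;
\item[ii)] $h|_\Gamma$ has $n$ distinct critical points in $\Gamma_O$, depending holomorphically on $t$, whose values belong respectively to the discs $D(a_j+t_j,r)$.
\end{itemize}
Then, for $r$ small and for all sufficiently small $\epsilon$, the corresponding family of endomorphisms satisfies $\Tb^n\ne0$ in the interior of $\cali P$.
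\end{lemma}

\begin{proof}
Let $V_j=\{w=v_j(t,z)\}$, for $1\le j\le n$, be the flat graphs associated to the critical points of ii). Write $S_j=dd^cG_j$ for their currents. When $\epsilon$ is small, we have $|v_j-a_j-t_j|<2r$ and $w(K_t)\subset\bigcup_aD(a,2r)$. For $r$ small, $S_j$ is therefore supported in $\{|t_j|\le4r\}$.

By i), every point of $\mathbb D$ has a preimage in $\Delta\times D(a_j,2r)$ when $\epsilon$ is small. Since $f_t^*\mu_t=d^k\mu_t$, this set has $\mu_t$-measure at least $d^{-k}$. We deduce from \eqref{GV} that, for $r$ small,
$$G_j\le d^{-k}\log(5r)+C\quad\text{if }|t_j|<r,\qquad G_j\ge\log(\rho/4)\quad\text{if }\rho/2<|t_j|<\rho,$$
where $C$ only depends on $O$. Fix $r<\rho/16$ such that the first bound is smaller than the second one. By the minimum principle, $G_j$ is not harmonic in $t_j$ when the other variables are fixed. The mass $m_j$ of its Laplacian on such a disc is the period of the closed form $d^cG_j$ on $\{4r<|t_j|<\rho\}$. It is thus a positive constant.

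We now argue as for the intersection of horizontal and vertical currents in \cite{DS1}. Regularize $S_j$ by convolution. On a slightly smaller polydisc we get a smooth closed form supported in $\{|t_j|\le\rho/2\}$, with integral $m_j$ on the $t_j$-discs. By the Poincar\'e lemma with compact vertical supports, it equals $m_j\alpha_j+d\beta_j$. Here $\alpha_j$ is a bump form of integral one in the variable $t_j$, and both $\alpha_j$ and $\beta_j$ are supported in $\{|t_j|\le3\rho/4\}$. By Stokes' formula, the product of the $n$ regularized forms has integral $m_1\cdots m_n$.

These products are supported in a fixed compact set. As the $G_j$ are locally bounded, they converge to $S_1\wedge\cdots\wedge S_n$, which is therefore non-zero. We conclude with \eqref{decomp}.
\end{proof}

{\it Step $3$: Skew products with $N_1$ independent bifurcations.}\\

Let $Z:=\{\zeta\in\C^{k-1}\;\colon\;\zeta_l^d=1\text{ for all }l\}$. Choose an affine function $\ell$ on $\C^{k-1}$ which is injective on $Z$ and such that $A:=\ell(Z)$ contains $-2$ and $2$. Let $O$ be as in Step 2.

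Let $E$ be the space of polynomials $c(z,\sigma)$ of total degree at most $d$, of degree at most $d-2$ in $\sigma$, and of degree at most $d-1$ in each $z_l$. Its dimension is $\binom{d+k}{k}-1-k-(k-1)=N_1$. For $c\in E$ and $B>0$ we set, in affine coordinates,
$$P_l:=z_l^d-1,\qquad Q:=1,\qquad R:=\Ch_d(\sigma)+c(z,\sigma),\quad\text{where }\sigma:=B\,(w-\ell(z)).$$
The homogenized forms of degree $d$ have no common zero, and $\Gamma\cap\C^k=Z\times\C$.

Let $\sigma_1,\dots,\sigma_{d-1}$ be the critical points of $\Ch_d$. For $c$ small, $h|_\Gamma$ has simple critical points, whose values $b_{\zeta,\nu}(c)$ are close to $\pm2$ and do not depend on $B$. The differential of $b_{\zeta,\nu}$ at $0$ is $c\mapsto c(\zeta,\sigma_\nu)$. The degree conditions show that an element of $E$ which vanishes at all the points $(\zeta,\sigma_\nu)$ is zero. Hence $N_1$ of the functions $b_{\zeta,\nu}-b_{\zeta,\nu}(0)$ are local coordinates $t_1,\dots,t_{N_1}$ on $E$ at $0$. We take for $\cali P$ a small polydisc in these coordinates.

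On the line $\{\zeta\}\times\C$, the set $\Gamma_O$ is contained in $\{|w-\ell(\zeta)|\le C/B\}$ and is mapped onto $\overline O$ by $h$. For $B$ large we thus get models which satisfy the assumptions of Lemma \ref{L2}, and so $\Tb^{N_1}\ne0$ on a family contained in $\cali U$. When $k=2$, its members are regular skew products over $(z^d-1)/\epsilon$. This proves the last assertion of Lemma \ref{LemmaTech}.\\

{\it Step $4$: A curve with $N_2$ independent critical points and few critical values.}\\

From now on we assume that $d\ge2k+3$, since otherwise $N_2\le0$. We set $e:=d-2k-1$. In this step the forms $P,R,Q$ have common zeros. These will be used in Step 5 to place the Julia set near the critical values.

Let $x_0,\dots,x_k$ be homogeneous coordinates and let $\ell_0$ be a generic linear form. Fix $2k+1$ distinct points $b_1,\dots,b_{2k+1}$ on $\{\ell_0=0\}$, outside the coordinate hyperplanes.

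\begin{lemma}\label{L3}
There are forms $P,R,Q$ of degree $d$, whose common zeros are exactly the points $b_s$, and a set $A\subset\C$ with $2k+2$ elements, such that:
\begin{itemize}
\item[i)] $\Gamma$ is a smooth reduced curve, transverse to $\{\ell_0=0\}$ at each $b_s$, and $Q|_\Gamma$ has a simple zero at each $b_s$, so that $h|_\Gamma$ extends to these points with finite values;
\item[ii)] the finite set $\Gamma\cap h^{-1}(A)$ does not meet $\{\ell_0=0\}$, and in particular contains no $b_s$;
\item[iii)] $h|_\Gamma$ has exactly $N_2$ critical points above $A$, all of them simple. Their critical values have independent differentials on the space of perturbations of $(P,R,Q)$ which vanish at the points $b_s$.
\end{itemize}
\end{lemma}

\begin{proof}
The ideal sheaf of $\{b_1,\dots,b_{2k+1}\}$ is generated by forms of degree $2k+1$. Let $q_0,\dots,q_k$ be generic such forms, and set
$$F_i:=x_i^e\,q_i,\qquad0\le i\le k.$$
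The common zeros of the $F_i$ are the points $b_s$. At each of them, the differentials $dF_i$ are non-zero and have rank $k$. So $F=[F_0:\dots:F_k]$ lifts to a morphism on the blow-up of these points. It maps each exceptional divisor isomorphically onto a hyperplane which is not a coordinate hyperplane.

Let $\Lambda$ be a generic line in the target, and let $a_i$ be its intersection with the $i$-th coordinate hyperplane. Let $P$ be the pull-back by $F$ of $k-1$ linear equations of $\Lambda$, and let $h=R/Q$ be the pull-back of a generic affine coordinate on $\Lambda$. Then i) holds by Bertini's theorem.

Since $a_i$ is a generic point of its hyperplane, the fiber $\Gamma\cap h^{-1}(a_i)$ avoids $\{\ell_0=0\}$. By generic smoothness, it consists of simple points on $\{q_i=0\}$ and of the set $Y_i:=\Gamma\cap\{x_i=0\}$. The curve $\Gamma$ is transverse to $\{x_i=0\}$, and $h-a_i$ vanishes to order $e$ at the points of $Y_i$.

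The set $Y_i$ is a reduced complete intersection of $k-1$ hypersurfaces of degree $d$ in $\{x_i=0\}\simeq\P^{k-1}$. No non-zero form of degree less than $d$ on this space vanishes on it. Starting from the smallest one, we may therefore choose subsets
$$Y_i^{e-1}\subset\cdots\subset Y_i^1\subset Y_i^0\subset Y_i,\qquad|Y_i^j|=\binom{d-2-j+k-1}{k-1},$$
such that $Y_i^j$ imposes independent conditions on the forms of degree $d-2-j$. Then $Y_i^j\cup\{y\}$ imposes independent conditions on the forms of degree $d-1-j$, for every $y\in Y_i$. We denote by $e(y)$ the number of indices $j$ such that $y\in Y_i^j$.

We now replace $F$ by $F+\ell_0G$, where $G=(G_0,\dots,G_k)$ is a small system of forms of degree $d-1$, and we keep the same line $\Lambda$. This preserves the common zeros and the property i). Near $y\in Y_i$, the function $\xi:=x_i/\ell_0$ is a coordinate on the perturbed curve. For some constant $\kappa_i\ne0$, we have on this curve
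$$h-a_i=\kappa_i\,\frac{x_i^eq_i+\ell_0G_i}{Q}=\sum_{j\ge0}c_{y,j}(G)\,\xi^j.$$
For $j<e$, the differential of $c_{y,j}$ at $G=0$ only involves $G_i$. Consider the direction $G_i=x_i^jH$, where $H$ has degree $d-1-j$. In this direction the derivatives of $c_{y,0},\dots,c_{y,j-1}$ vanish, and that of $c_{y,j}$ is a non-zero multiple of $H(y)$. This triangular structure shows that the functions
\begin{equation}\label{coeff}
c_{y,j},\qquad y\in Y_i,\quad0\le i\le k,\quad0\le j<e(y),
\end{equation}
have independent differentials at $0$. It also shows that they remain independent when one adds a single function $c_{y,e(y)}$ with $e(y)<e$.

The common zero set $\Sigma$ of the functions \eqref{coeff} is thus smooth near $0$. For $G\in\Sigma$ we write $h-a_i=\xi^{e(y)}g_y(G,\xi)$. If $e(y)=e$, then $g_y$ does not vanish near $(0,0)$. If $e(y)<e$, then $g_y$ is a submersion in the variable $G\in\Sigma$ near $(0,0)$. By Sard's theorem, there is a small $G^1\in\Sigma$ such that all the functions $g_y(G^1,\cdot)$ have only simple zeros near $0$, and such that $\gamma_y:=g_y(G^1,0)\neq0$. For $G=G^1$, the only critical points of $h|_\Gamma$ above the $a_i$ are the points $\xi=0$ with $e(y)\ge2$, where the local degree is $e(y)$.

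Complete \eqref{coeff} into a system of coordinates near $G^1$, and freeze the additional coordinates. For $\tau>0$ small and $e(y)\geq1$, choose $\rho_y$ with $\gamma_y\rho_y^{e(y)}=\tau$, and set
$$\xi=\rho_y\sigma,\qquad c_{y,j}=\tau\rho_y^{-j}\theta_{y,j}\quad(j<e(y)).$$
As $\tau\to0$, locally uniformly in $(\theta,\sigma)$, the parameter $G$ tends to $G^1$ and
$$\frac{h-a_i}{\tau}\longrightarrow\sigma^{e(y)}+\sum_{j<e(y)}\theta_{y,j}\,\sigma^j .$$
Near the Chebyshev polynomial $\Ch_{e(y)}$, the critical values of the limit have independent differentials with respect to $\theta_y$. By the implicit function theorem, for $\tau$ small we may choose $\theta$ so that the $e(y)-1$ critical points of $h|_\Gamma$ near each $y$ are simple, with values in $\{a_i-2\tau,a_i+2\tau\}$, and so that all these critical values have independent differentials.

We set $A:=\{a_i\pm2\tau\;\colon\;0\le i\le k\}$. For $\tau$ small, ii) holds and there is no other critical point above $A$. The number of critical points obtained is
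$$\sum_{i=0}^k\sum_{j=1}^{e-1}|Y_i^j|=(k+1)\sum_{s=2k}^{d-3}\binom{s+k-1}{k-1}=N_2 .\qedhere$$
\end{proof}

{\it Step $5$: Construction of the corresponding models.}\\

Adding to $R$ a multiple of $Q$, we may assume that $A=\{0,\alpha_1,\dots,\alpha_{2k+1}\}$. By Lemma \ref{L3} iii), there is a holomorphic family $(P_t,R_t,Q_t)$, with $t$ near $0\in\C^{N_2}$, which vanishes at the points $b_s$ and whose $N_2$ critical values are $a_j+t_j$, where now $a_1,\dots,a_{N_2}\in A$ denote their values at $t=0$.

Choose a generic linear form $\ell_1$. It does not vanish at the points $b_s$, and the restriction of $\ell_1/\ell_0$ to $\Gamma$ is an injective immersion on $\Gamma\cap h^{-1}(A)$. We fix $O$ as in Step 2 with $\rho_0$ small, and then a small polydisc $\cali P$, so that for all $t\in\cali P$:
\begin{itemize}
\item[--] $h(b_s)\notin\overline O$ for every $s$;
\item[--] $\ell_1/\ell_0$ is finite on $\Gamma_O$ and is an injective immersion there;
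\item[--] the only critical points of $h|_\Gamma$ in $\Gamma_O$ are the $N_2$ marked ones.
\end{itemize}
These properties, and those of Lemma \ref{L3} i), persist under small perturbations which move the common zeros slightly.

Let $r>0$ be given. For $\delta>0$ small we use the affine chart $\{\ell_0\ne0\}$, with last coordinate
$$w:=\delta\,\ell_1/\ell_0.$$
As $\ell_0(b_s)=0$, there are points $b_s^\delta$ at distance $O(\delta)$ from $b_s$ such that $w(b_s^\delta)=\alpha_s$. The points $b_s$ impose independent conditions on the forms of degree $d$. We may thus modify $(P_t,R_t,Q_t)$ by $O(\delta)$, holomorphically in $t$, so that the common zeros become the points $b_s^\delta$.

Fix $\delta$ so small that $w(\Gamma_O)\subset D(0,r/2)$ and that the critical values have moved by less than $r/2$. Since $w|_\Gamma$ has a simple pole close to $b_s^\delta$, it is a local coordinate on $\Gamma$ at this point.

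Finally, let $R'$ be a form of degree $d$ which vanishes at none of the points $b_s^\delta$. Replace $R_t$ by $R_t+\beta R'$, with $\beta\ne0$ small. This does not change $\Gamma$, and it removes all the common zeros. We denote the new function by $h_\beta$.

Outside fixed small neighbourhoods of the points $b^\delta_s$, the function $h_\beta$ tends to $h$ as $\beta\to0$. There, $\Gamma\cap h_\beta^{-1}(\overline O)$ is embedded by $w$ in $D(0,r)$ and is mapped onto $\overline O$. It contains $N_2$ simple critical points, with values in the discs $D(a_j+t_j,r)$, and no other critical point.

Near $b_s^\delta$, the function $\xi:=Q/R'$ is a coordinate on $\Gamma$, and
$$h_\beta(\xi)=h(\xi)+\beta/\xi,\qquad h(0)\notin\overline O.$$
For $a\in\overline O$, the equation $\xi\,(a-h(\xi))=\beta$ has a unique small solution, which is simple and is $O(\beta)$. The part of $\Gamma\cap h_\beta^{-1}(\overline O)$ near $b_s^\delta$ therefore contains no critical point and is mapped bijectively onto $\overline O$. For $\beta$ small, $w$ embeds it in $D(\alpha_s,r)$.

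All these estimates are uniform for $t\in\cali P$. We have obtained models which satisfy the assumptions of Lemma \ref{L2} with $n=N_2$, so that $\Tb^{N_2}\ne0$ on a family contained in $\cali U$. Together with Step 3, this gives the assertion b) and ends the proof of Lemma \ref{LemmaTech}.\qed

\end{document}
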